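\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newcommand{\PPA}{\textsf{PPA}}
\newcommand{\PPAD}{\textsf{PPAD}}
\newcommand{\NP}{\textsf{NP}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\pr}{\operatorname{pr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{inftheorem}{Informal Theorem}
\newtheorem*{remark*}{Remark}

\title{The Complexity of Consensus Division in Every Rational Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of cutting from a segment a subset on which $n$ given probability measures all take the value $\alpha$. For $\alpha=\ell/k$ in lowest terms, Goldberg and Li showed that $\frac{2(k-1)}{k}n-O(1)$ cuts can be necessary. For some ratios they matched this bound and placed the search problem in \PPA-$k$ under Turing reductions. They left open whether finding such a division is hard.

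We determine the complexity of exact division for every rational ratio:
\begin{enumerate}
\item $\frac{2(k-1)}{k}n$ cuts always suffice, and finding them is in \PPA-$k$ under Turing reductions;
\item finding them is \PPA-$k$-hard, even if $n^{1-\delta}$ further cuts are allowed.
\end{enumerate}
Thus the problem is \PPA-$k$-complete under Turing reductions, and under many-one reductions when $k$ is a prime power.
\end{abstract}

\section{Introduction}

Total search problems are classified by the argument that guarantees a solution. Papadimitriou~\cite{Pap94} introduced the class \PPA\ for parity arguments, and the classes \PPA-$k$ for counting modulo $k$. The best-known \PPA-complete problem comes from fair division. It is \emph{consensus-halving}: split a segment with $n$ cuts into two shares that $n$ agents all value equally~\cite{FG18,FG19}.

In \emph{imbalanced consensus division}, or $\alpha$-ICD, all agents must value one of the two shares at a prescribed fraction $\alpha$ of the whole. Stromquist and Woodall~\cite{SW85} proved that $2n$ cuts suffice. Goldberg and Li~\cite{GL23} found that the number of cuts depends on the denominator of $\alpha$. For $\alpha=\ell/k$ they proved a lower bound of $\frac{2(k-1)}{k}n-k$. For ratios in a certain set $Q^*$, which omits $2/5$ and $4/9$ for example, they showed that $\frac{2(k-1)}{k}n$ cuts suffice and can be found with a \PPA-$k$ oracle. They conjectured that the bound holds for all rationals, asked for any hardness result, and proposed $\alpha$-ICD as a candidate complete problem for \PPA-$k$.

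\subsection{Our Contribution}

We show that the denominator also determines the complexity. The upper bound is the easier half, and is proved in Section~\ref{sec:UB}.

\begin{inftheorem}
For every rational $\alpha=\ell/k$, a solution with $\frac{2(k-1)}{k}n$ cuts exists, and finding one is in \PPA-$k$ under Turing reductions.
\end{inftheorem}

Our main result is the matching hardness, proved in Sections~\ref{sec:gadgets} and~\ref{sec:hard}.

\begin{inftheorem}
For every $\alpha=\ell/k\in(0,1)$ in lowest terms and every $\delta>0$, finding a solution with $\frac{2(k-1)}{k}n+n^{1-\delta}$ cuts is \PPA-$k$-hard.
\end{inftheorem}

For instance, cutting off a third with $4n/3$ cuts is \PPA-$3$-complete, and cutting off two fifths with $8n/5$ cuts is \PPA-$5$-complete. Up to Turing reductions, the complexity depends only on the set of primes dividing $k$.

\begin{remark*}
These results concern exact solutions, or equivalently inverse-exponential error. This is the setting of the \PPA-$k$ membership theorem in~\cite{GL23}. We do not prove hardness for inverse-polynomial error.
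\end{remark*}

There are two obstacles when $k\ge3$. A solution is a single set, so there is no cyclic symmetry to exploit. It also has linearly more cuts than there are equations, so the usual gates do not determine their outputs. We treat the spare freedom as a guess about $k-1$ imaginary companion sets. Our gadgets charge for inconsistent guesses, and the tight bound on the number of cuts leaves almost nothing to pay with. From a consistent guess we extract a nearly vertex-transitive structure. It has an approximate symmetry of order $p$, for any chosen prime $p\mid k$, and this symmetry locates a solution of a \PPA-$p$-complete problem.

\subsection{Background, Related Work}

The case $k=2$ of our results is known. Consensus-halving is \PPA-complete~\cite{FG18,FG19}, also with $n^{1-\delta}$ extra cuts~\cite{FHSZ20} and with constant error~\cite{DFHM22}. For other ratios, the hardness result of~\cite{GL23} is that minimizing the number of cuts for a given instance is \NP-hard. This says nothing about the total problem. Unequal splitting of separable necklaces is studied in~\cite{SSW25}.

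Division into $k$ equal shares needs $(k-1)n$ cuts~\cite{Alo87}. Filos-Ratsikas, Hollender, Sotiraki and Zampetakis placed it in \PPA-$k$ under Turing reductions~\cite{FHSZ21} and proved it \PPAD-hard for $k=3$~\cite{FHSZ20}. Hardness of that problem does not transfer to ours, because the known reduction goes from $(1/k)$-ICD to equal division.

We borrow several ideas. The induction over primes in Section~\ref{sec:UB} follows~\cite{Alo87,GL23}. Our cost function and name gadget are modelled on the lower-bound instance of~\cite{GL23}. Averaging over copies of a circuit comes from~\cite{FG18}, and absorbing extra cuts with disjoint copies comes from~\cite{FHSZ20}. Lemma~\ref{lem:h} is a computational form of the skeleton argument of Avvakumov, Karasev and Skopenkov~\cite{AKS23}. The appendix uses the stack encoding of~\cite{SS95} and the median trick of~\cite{FGHS22}.

\section{Preliminaries}

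Fix $\alpha=\ell/k\in(0,1)$ in lowest terms. We write $\T=\R/\Z$ and $\D$ for the closed unit disc in $\mathbb{C}$, and we use the maximum metric on products. Given $x_1,\dots,x_k$ and $P\subseteq[k]$, put $x(P)=\sum_{j\in P}x_j$. The \emph{sides} of an edge of a tree are the two vertex sets that it separates. The \emph{cuts} of a finite union of nondegenerate intervals are its boundary points in the interior of the segment, after touching intervals are merged.

\begin{definition}[$\alpha$-ICD with $c(n)$ cuts]
\textbf{Input:} probability measures $\mu_1,\dots,\mu_n$ on $[0,1]$ whose densities are step functions, with rational data written in binary.

\textbf{Output:} a union of intervals $A$ with at most $c(n)$ cuts and $\mu_i(A)=\alpha$ for all $i$.
\end{definition}

A solution with small enough error $2^{-\poly}$ can be made exact without adding cuts~\cite{EY10,GL23}. Indeed, keep the order of the cuts, and keep each one between the same two breakpoints of the densities. The least possible error is then the value of a linear program of polynomial bit size, so it is zero.

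We use the following results on the classes \PPA-$k$.

\begin{theorem}[\cite{Hol21,GKSZ20}]\label{thm:classes}
A problem is \PPA-$k$-hard if it is \PPA-$p$-hard for every prime $p\mid k$. For such $p$, the class \PPA-$p$ is contained in \PPA-$k$ and is closed under Turing reductions.
\end{theorem}

Let $R_p$ be the star whose points are the pairs $(g,t)\in\Z_p\times[0,1]$, with all $(g,0)$ identified. The group $\Z_p$ acts on $R_p^d$ by shifting every $g$. The \emph{boundary} of $R_p^d$ consists of the points with some $t$ equal to $1$.

\begin{theorem}[$\Z_p$-star Tucker~\cite{FHSZ21}]\label{thm:star}
Let $p$ be prime. Suppose a circuit labels the grid of mesh $2^{-b}$ in $R_p^{(p-1)n}$ by $\Z_p\times[n]$, equivariantly on the boundary. Then, for some $i$, some grid cell has vertices with all $p$ labels $(g,i)$. Finding them is in \PPA-$p$.
\end{theorem}

\begin{theorem}[Polygon Tucker~\cite{FHSZ21,ABB20}]\label{thm:polygon}
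For an odd prime $p$ the following problem is \PPA-$p$-hard. A circuit colours an exponentially fine edge-parallel triangulation of the regular $p$-gon by $\Z_p$, so that rotating a boundary vertex by $2\pi/p$ adds $1$ to its colour. Find a triangle with three colours, or with two distinct non-consecutive colours.

For $p=2$ the same holds for a triangulated square grid with colours $\pm1,\pm\mathrm{i}$, opposite at antipodal boundary vertices. Here one must find a triangle with two opposite colours.
\end{theorem}

We also need two facts about a \emph{fixed} compact semialgebraic set~\cite{BCR98}. The first is the {\L}ojasiewicz inequality: if $u,v\ge0$ are continuous semialgebraic functions on the set and $v$ vanishes wherever $u$ does, then $v=O(u^c)$ for some $c>0$. The second concerns a fixed continuous semialgebraic map on the set, everything being defined over $\mathbb{Q}$. Given a rational point, we can compute in polynomial time, to polynomially many bits, an element whose image is nearest to that point. This follows from quantifier elimination and binary search. We regard $\T$ as semialgebraic through a fixed piecewise-linear embedding $\iota:\T\to[-1,1]^2$.

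\section{Upper Bound and Membership in \PPA-$k$}\label{sec:UB}

\begin{theorem}[Upper Bound]\label{thm:UB}
Every instance of $\alpha$-ICD has a solution with at most $\frac{2(k-1)}{k}n$ cuts. Finding one is in \PPA-$k$ under Turing reductions, and in \PPA-$p$ if $k$ is a power of the prime $p$.
\end{theorem}

The proof in~\cite{GL23} splits one set into $p$ disjoint shares. To reach all ratios, we equalize $p$ sets that may overlap.

\begin{lemma}\label{lem:exchange}
Let $p$ be prime, let the sets $B_j$, $j\in\Z_p$, have $c$ cuts in total, and let $\varepsilon>0$ be given in binary. There are sets $A_j$ with at most $c+2(p-1)n$ cuts in total such that $\sum_j1_{A_j}=\sum_j1_{B_j}$ and $|\mu_i(A_j)-\mu_i(A_{j'})|\le\varepsilon$ for all $i,j,j'$. Finding them is in \PPA-$p$.
\end{lemma}

\begin{proof}
View a tuple of sets as a step function $[0,1]\to\{0,1\}^p$. Its number of cuts is its total variation in the Hamming metric. A comparator sorts two given coordinates. It does not increase Hamming distances, and it changes at most two coordinates. Hence applying it on all of $[0,1]$ adds no cuts, and applying it on a tail $[u,1]$ adds at most two.

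Fix a sorting network on $p$ coordinates. As $t$ runs from $0$ to $1$, apply its comparators one after another, each on a tail that grows linearly from nothing to $[0,1]$. This defines an operation $O_t$ that adds at most two cuts. It is the identity for $t=0$, and for $t=1$ its result depends only on the sum of the coordinates. Let $O_{g,t}$ be its conjugate by the cyclic shift $g$.

To a point $((g_s,t_s))_s\in R_p^{(p-1)n}$ assign the tuple $(A_j)$ obtained from $(B_j)$ by applying the $O_{g_s,t_s}$ in order. It has the required sum and number of cuts. The assignment is equivariant on the boundary, because $O_{g,1}$ erases the effect of all earlier operations. Comparators are non-expansive in $L^1$, so the values $\mu_i(A_j)$ are Lipschitz in the point, with a constant of polynomial bit size.

Label a grid point by $(j,i)$ as follows. Let $i$ be the first agent maximizing the spread $\max_j\mu_i(A_j)-\min_j\mu_i(A_j)$. Choose $j$ among the maximizers of $\mu_i(A_j)$ by a fixed equivariant rule. Such a rule exists because $\Z_p$ acts freely on its nonempty proper subsets. Points where all spreads vanish already solve the problem, and are labelled in any way that is equivariant on the boundary.

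Apply Theorem~\ref{thm:star} with a fine enough grid. If no returned vertex has all spreads zero, then each $j$ is a maximizer for the same agent $i$ somewhere in one cell. The spread of $i$ is then at most $\varepsilon$ at the returned vertices, where it is the largest spread.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:UB}]
We use induction on $k$, allowing unreduced fractions. The ratios $0$ and $1$ are trivial. Write $k=pk'$ and $\ell=qk'+\ell'$, with $p$ prime, $0\le\ell'<k'$ and $q<p$. Let the $B_j$ consist of $q$ copies of $[0,1]$, one solution for $\ell'/k'$, and empty sets. Each set from Lemma~\ref{lem:exchange} has all its measures within $\varepsilon$ of $\ell/k$. One of them has at most
\[
\frac1p\Bigl(2n\Bigl(1-\frac1{k'}\Bigr)+2(p-1)n\Bigr)=2n\Bigl(1-\frac1k\Bigr)
\]
cuts. Make it exact by linear programming. Theorem~\ref{thm:classes} gives the membership claims.
\end{proof}

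\section{Gadgets That Need No Extra Cuts}\label{sec:gadgets}

Fix $\delta\in(0,1)$ and an integer $m\ge2k$ with $m\ell\equiv1\pmod k$. Let $N$ be a sufficiently large integer parameter. Constants may depend on $\alpha$ and $\delta$, but not on $N$.

\subsection{Networks}

A \emph{network} occupies a segment divided into unit \emph{cells} $[i,i+1)$. Each cell belongs to one \emph{gate}, and the number of cells of each gate is congruent to $m$ modulo $k$. A \emph{state} is a union of intervals $A$ in the segment. A cut $u$ has sign $\sigma(u)=+1$ if $A$ lies to its right, and $-1$ otherwise. A \emph{wire} is a function of the state of the form
\[
\sum_{\text{cuts }u}\sigma(u)w(u)=-\int_Aw',
\]
where $w$ is continuous, piecewise linear and zero at the ends of the segment. Each gate has an input wire $x$ and imposes the equation
\begin{equation}\label{eq:gate}
\text{length of $A$ in its cells}=\alpha\cdot(\text{number of its cells})+2^{-N}x/k .
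\end{equation}
The \emph{size} of a network bounds its description length and all the values $|w|$. A state is \emph{valid} if it satisfies every gate equation and every wire in use has absolute value at most $2^{N/2}$.

The \emph{mark} of a cut $u$ is $s=k\sigma(u)u\in\R/k\Z$. The length of $A$ in a cell is congruent modulo $1$ to $-\sum\sigma(u)u$, summed over the cuts in that cell. So~\eqref{eq:gate} implies that the marks of a gate satisfy
\begin{equation}\label{eq:marks}
\textstyle\sum s\equiv-1-2^{-N}x\pmod k .
\end{equation}
A mark $s$ has \emph{cost} $c(s)=c_0(s)+c_1(s)/(16k^2)$. Here $c_0$ and $c_1$ are continuous and $k$-periodic. We set $c_0(s)=s$ on $[\frac14,k-\frac14]$ and let $c_0$ be affine on $[-\frac14,\frac14]$. We set $c_1(s)=\|s\|\,(k-1-2\lfloor s\rfloor)$ on $[0,k)$, where $\|s\|$ is the distance to $\Z$. Note that $c(s)+c(-s)=k$. The \emph{excess} of a gate is
\[
\textstyle\sum c(s)-(k-1)+2^{-N/4}.
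\]
A \emph{gadget} is a set of gates together with a \emph{penalty} wire. Its excess is the sum of the excesses of its gates, plus the penalty.

\begin{lemma}\label{lem:network}
Suppose a network of size $\poly(N)$ is partitioned into gadgets, and a constant number $D$ of wires are designated as \emph{tests}. We can construct in polynomial time an instance of $\alpha$-ICD with the following property. Any solution with at most $\frac{2(k-1)}{k}n+n^{1-\delta}$ cuts yields a valid state in which all tests vanish and the total excess is at most $kD+2$.
\end{lemma}

\begin{proof}
Since $c-k/2$ is odd, the total cost plus all penalties equals $k/2$ times the number of cuts, plus a wire $W$. Let there be $G$ gates, and place $q$ copies of the network side by side. Impose the gate equations and the vanishing of the tests in each copy. Require also that the copies of $W$ sum to zero, and that $A$ has an $\alpha$ fraction of the total length.

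These are $n=q(G+D)+2$ conditions of the form $\int_A\varphi=\alpha\int\varphi$, with $\varphi$ a step function. By the last condition we may add constants to the other functions $\varphi$. After scaling, they are all probability densities on $[0,1]$.

In a solution, the excesses of the copies sum to at most
\[
(k-1)(qD+2)+\tfrac k2n^{1-\delta}+qG2^{-N/4}.
\]
For a large enough $q=\poly(N)$ this is at most $q(kD+2)$. All wires are bounded by $\poly(N)$, so the state of every copy is valid. Take the copy of least excess.
\end{proof}

\subsection{Ports}

A \emph{port} $(\sigma,r,S)$ consists of a sign $\sigma$, a \emph{size} $r\in[k-1]$ and a \emph{content} $S$, which lies in $\R$ or in a torus. Its \emph{opposite} is $(-\sigma,k-r,-S)$. A \emph{list for $x$} is a sequence of ports whose sizes sum to $k-1$ and whose contents sum to $-x$. One may think of a port as a guess for the total input of $r$ companion states. A \emph{readout} is a function on ports that takes opposite values at opposite ports, so it is determined by its values on positive ports. Its value on a list is the sum over the ports.

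The proof of the next lemma is in Appendix~\ref{sec:pf}.

\begin{lemma}\label{lem:gate}
Let $\kappa=1/(256k^2)$. In a valid state, a gate with input $x$ has excess $E\ge0$ and has $O(1+E)$ cuts. If $E<\kappa$, then its cuts have signs $\sigma_e$ and marks $r_e+2^{-N}S_e$, where $(\sigma_e,r_e,S_e)_e$ is a list for $x$ with $|S_e|<2^N/4$.
\end{lemma}

Any continuous piecewise-linear readout $\Gamma$ of this list is available as a wire. In the cells of the gate, set $w(u)=\Gamma(+,r,S)$ when $ku\equiv r+2^{-N}S\pmod k$ with $|S|\le2^N/4$. Let $w$ vanish at the ends of the cells and outside them, and interpolate linearly.

\begin{lemma}\label{lem:tree}
Take lists for $x_1,\dots,x_k$ whose ports are paired off into opposite pairs. Then the pairs are the edges of a tree on $[k]$. A port of the $j$-th list has size $|P|$ and content $x(P)$, where $P$ is the side of its edge that does not contain $j$.
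\end{lemma}

\begin{proof}
Summing the sizes in a component with $v$ vertices and $e$ edges gives $v(k-1)=ek$. Hence $v=k$ and $e=k-1$. For the second claim, sum the sizes and the contents of the lists in $P$. Each of the $|P|-1$ edges inside $P$ contributes $k$ and $0$, respectively.
\end{proof}

We call $P$ the \emph{far side} of the port. For a compact set $\Sigma$ of contents, $r\Sigma$ denotes its $r$-fold sumset.

\begin{lemma}[Lock]\label{lem:lock}
Let $\tau>0$ and $d_r(S)=\min\{1,\operatorname{dist}(S,r\Sigma)/\tau\}$. Put $w_r=2(2k)^{k-r}$. The \emph{$(\Sigma,\tau)$-lock} is the readout $w_rd_r(S)-w_{k-r}d_{k-r}(-S)$. On any list for $x$, its value is at least $\sum_ed_{r_e}(S_e)-kw_1d_1(x)$.
\end{lemma}

\begin{proof}
Since $-S_e=x+\sum_{e'\ne e}S_{e'}$, we have $d_{k-r_e}(-S_e)\le d_1(x)+\sum_{e'\ne e}d_{r_{e'}}(S_{e'})$. Also $k-r_e>r_{e'}$, so $w_{k-r_e}\le w_{r_{e'}}/(2k)$. Sum over the fewer than $k$ ports and use $w_r/2\ge1$.
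\end{proof}

\subsection{Names}

Call a finite set $I\subset\Z$ \emph{rigid} if the following holds for all $z_1,\dots,z_k\in I$ with sum zero: whenever $\sum_jf_jz_j=0$ for integers $|f_j|\le k$, all the $f_j$ are equal. In particular, distinct subsets of $[k]$ of the same size have distinct sums.

\begin{lemma}\label{lem:name}
There are a rigid set $I$ and a \emph{name gadget} of constant size, with zero penalty and a wire $z$, such that $z\in I$ in every valid state in which the gadget has excess less than $\kappa$.
\end{lemma}

\begin{proof}
Take a large constant $M_0\equiv m\pmod k$. There are $M_0$ \emph{row} gates with $m$ cells each, and $m-1$ \emph{column} gates with $M_0$ cells each. All inputs are zero. Lay the rows out one after another, and insert a cell of column $i$ between cells $i$ and $i+1$ of every row.

Suppose the excess is less than $\kappa$, and round every mark to its integer $r_e$. This preserves the gate equations, since the contents of each list sum to zero. No two cuts collide, since that would give two ports of one gate with sizes $r$ and $k-r$. Record the sign of the rounded cut, or $0$, at each point of $\frac1k\Z\setminus\Z$. Each entry of this vector is given by a wire. Let $z$ have these entries as its digits in base $2k^2+1$, and let $I$ be the set of values of $z$ on rounded states. An integer relation among $k$ such values, with coefficients at most $k$ in absolute value, holds digit by digit.

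Consider $k$ rounded states whose values $z_j$ sum to zero. Their cuts cancel in pairs. Each gate has fewer than $k$ cuts in each state. So all but $k^2m$ rows are \emph{clean}, meaning that no state cuts a column cell in that row. Delete the column cells of a clean row and rescale it to $[0,1]$. Each state has length $\alpha$ there. Giving a cut $u$ the content $\sigma(u)u\in\T$ therefore produces lists for $\alpha$. By Lemma~\ref{lem:tree}, $\sigma(u)u\equiv r\alpha\pmod1$. Hence every cut lies at a multiple of $1/k$, and its size is determined by its sign and position.

Let $\gamma$ be the readout equal to $r$ if $r<k/2$, or if $r=k/2$ and $\sigma=+1$, and equal to $r-k$ otherwise. At most one port of a list has size at least $k/2$, so $\gamma$ takes the value $k-1$ or $-1$ on a list. The $k$ values in a row sum to zero. Thus exactly one state, the \emph{leader} of the row, has value $k-1$.

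In a clean row, the value of $\gamma$ on a state is $\sum_{i<k}\gamma_i(y_{i+1}-y_i)$. Here the $\gamma_i$ are constants, and $y_i\in\{0,1\}$ records whether the state contains $(\frac{i-1}k,\frac ik)$. This interval contains the position of a column. By the equation of that column, the average of $y_i$ over the clean rows is $\alpha+O(1/M_0)$. So the average of $\gamma$ is $O(1/M_0)$, which exceeds $-1$ for large $M_0$. Hence every state is the leader of some row.

The value of $\gamma$ in a row is a linear function of the digits. If $\sum_jf_jz_j=0$, then a row with leader $j$ gives $kf_j=\sum_{j'}f_{j'}$. So $I$ is rigid.
\end{proof}

\subsection{Readers and Layers}

We need readouts that are given by circuits, and so have exponentially many pieces.

\begin{definition}
A \emph{reader} for given readouts, with accuracy $\tau$ and bound $Q$, is a gadget with an input wire $x$ and one output wire for each readout. In every valid state its excess $E$ must satisfy the following.
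\begin{enumerate}
\item $E\ge0$, and every output has absolute value at most $Q(1+E)$.
\item If $E<1/Q$, then we can compute from the state a list for $x$, with real contents $|S_e|\le2^N$, on which each readout is within $\tau E$ of its output. In this case the reader \emph{works}.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:reader}
Suppose Boolean circuits define functions $g_i$, bounded by a constant, on the positive ports with contents in the grid $2^{-b}\Z\cap[-2^{N+1},2^{N+1}]$. There are readouts $\Gamma_i$ such that, for $|S|\le2^N$, the value $\Gamma_i(+,r,S)$ lies between two values of $g_i(+,r,\cdot)$ at grid points within $2^{1-b}$ of $S$. They have a reader with accuracy $2^{-b}$ whose size, bound and construction time are polynomial in $N$, $b$ and the total circuit size.
\end{lemma}

This is proved in Appendix~\ref{sec:pf}. We now extend it to vector inputs. A readout on $\T^d$ is specified by a polynomial-time algorithm for its values on positive ports with dyadic contents. Readouts given by a formula are evaluated to within $2^{-N}$.

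\begin{lemma}\label{lem:layer}
Let $F_0,\theta>0$ be constants, and let $x$ be a vector of $d\le\poly(N)$ wires. Take $\poly(N)$ readouts on $\T^d$, bounded by a constant. We can construct in time $\poly(N)$ a set of readers, called a \emph{layer}. Some of them are called \emph{relays} and have one output for each readout. In every valid state in which the layer has excess at most $F_0$:
\begin{enumerate}
\item All but a $\theta$ fraction of the relays are \emph{good}. The others contribute at most $\theta$ to the average absolute value of each output.
\item For each good relay we can compute a list for $x\bmod1$. Each output is within $2^{-N}$ of a sum with one term for each port. This term lies between two values of the readout at ports of the same sign and size, whose contents are within $2^{-N}$ of the content of that port.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=2^{2N}$, let the integer $Y$ be a large constant times $d$, and use Lemma~\ref{lem:reader} with $2^{-b}\le B^{-d-1}/(10Y)$. A \emph{group} consists of $d$ rounding readers and $Y$ relays.

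The $i$-th rounding reader has input $x_i$. For each $y\in[Y]$ it has the readout that sends $(+,r,S)$ to the fractional part of $\lfloor BS+y/Y\rfloor/B$. Let $-z_{i,y}$ be the output. Relay $y$ has input $\sum_iB^{-i}z_{i,y}$. It applies the given readouts to the ports $(\sigma,r,\vec S)$, where $\vec S=(B^iS\bmod1)_{i\in[d]}$.

Suppose all readers in the group work. The discontinuities for different $y$ are at least $1/(BY)$ apart, so each port of a rounding reader is within $2^{1-b}$ of a discontinuity for at most one $y$. Discard these at most $kd$ values of $y$, and call the remaining relays good. For a good relay, $z_{i,y}$ is within $2^{-b}$ of a multiple of $1/B$. That multiple is at most $k$ in absolute value and is congruent to $x_i+O(1/B)$ modulo $1$. Hence $B^i$ times the input of the relay is $x_i+O(1/B)$ modulo $1$, and $\sum_e\vec S_e=-x+O(1/B)$. Moving one content by $O(1/B)$ gives the list in (2).

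Take many groups. The bound $Q$ of the readers does not depend on the number of groups. At most $F_0Q$ groups contain a reader that does not work, and their outputs are at most $Q(1+F_0)$. In the other groups all outputs are $O(1)$. So (1) holds with $\poly(N)$ groups.
\end{proof}

\section{\PPA-$k$-Hardness for the Optimal Number of Cuts}\label{sec:hard}

\begin{theorem}[Hardness]\label{thm:hard}
For every $\alpha=\ell/k\in(0,1)$ in lowest terms and every $\delta>0$, the problem $\alpha$-ICD with $\frac{2(k-1)}{k}n+n^{1-\delta}$ cuts is \PPA-$k$-hard under many-one reductions.
\end{theorem}

Together with Theorem~\ref{thm:UB}, this gives the classification.

\begin{corollary}
The problem $\alpha$-ICD with $\lfloor\frac{2(k-1)}{k}n\rfloor$ cuts is \PPA-$k$-complete under Turing reductions. If $k$ is a power of a prime $p$, it is \PPA-$p$-complete under many-one reductions.
\end{corollary}

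By Theorem~\ref{thm:classes}, it suffices to fix a prime $p\mid k$ and reduce from the Tucker problem of Theorem~\ref{thm:polygon}. The number $D$ of tests will depend only on $k$. Put
\[
F_0=kD+2,\qquad F=\lceil F_0/\kappa\rceil,\qquad L=kF+1,\qquad\omega=e^{2\pi\mathrm{i}/p}.
\]
Fix a rational $\lambda>0$ with $\lambda k^2|z|<1/2$ for all $z\in I$. Objects that depend only on these constants are built into the reduction.

\subsection{A Map That Breaks Symmetries of Order $p$}

\begin{lemma}\label{lem:h}
The Tucker instance yields a map $h:(\T^L)^p\to\D$, computable in polynomial time to polynomially many bits and with Lipschitz constant $2^{\poly}$, such that:
\begin{enumerate}
\item shifting the $p$ arguments cyclically multiplies $h$ by $\omega$;
\item given a rational point $y$ with $|h(y)|<1$ and with two entries at distance at least $\lambda/2$, we can solve the instance in polynomial time.
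\end{enumerate}
\end{lemma}

\begin{proof}
For odd $p$, identify the colour $g$ with $\omega^g$. Extend the colouring linearly over the triangles. The result has modulus at least $1/2$ outside the solution triangles. Double it, retract onto $\D$, and identify the polygon radially with $\D$. This gives $f:\D\to\D$ with $f(\omega w)=\omega f(w)$ for $|w|=1$, and with $|f|=1$ outside the solution triangles.

Let $X$ be the unit sphere, in the maximum norm, of the space of zero-sum $p$-tuples from $\R^{2L}$. The cyclic shift acts freely on $X$. Fix an invariant rational triangulation. We define equivariant maps $h_d$ from its $d$-skeleton to $\D$. Let $h_0$ send the vertices equivariantly to powers of $\omega$. Choose one $d$-simplex in each orbit. Write its points as $(1-t)o+tv$, where $o$ is the barycentre and $v$ lies on the boundary. With $w=h_{d-1}(v)$, set
\[
h_d=(1-t)f(tw)+t|w|\,f(tw/|w|),
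\]
where the last term is zero if $w=0$. On the $(d-1)$-skeleton use the same formula with $t=1$. There it is equivariant, so $h_d$ extends to the other simplices by equivariance. Each step multiplies the Lipschitz constant by at most $2^{\poly}$, and there are $O(1)$ steps. Let $h_X$ be the last map.

If $|w|=1$, then $h_d=f(tw)$. So if $|h_X|<1$ at a point, the first step of its evaluation at which the modulus drops evaluates $f$ in a solution triangle. We can approximate the $O(1)$ points $tw$ and inspect the triangles near them.

Finally, let $v(y)$ be the tuple $(\iota(y_i))_i$ minus its mean, with $\iota$ applied to each coordinate. Put $h(y)=\min\{1,K\|v\|_\infty\}\,h_X(v/\|v\|_\infty)$, and $h(y)=0$ if $v=0$. For a large enough constant $K$, the first factor is $1$ whenever two entries of $y$ are $\lambda/2$ apart.
\end{proof}

Choose $N$ polynomial in the size of the instance, and so large that $h$ has Lipschitz constant at most $2^{\sqrt N}$. A quantity is \emph{negligible} if it is $2^{-\Omega(N)}$.

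\subsection{Transcripts and Executions}

We first describe an error-free process of constant size. The network will contain many approximate copies of it.

Define a vector-valued readout $\psi$ on ports with contents in $\T^d$. The vector $\psi(+,r,S)$ has $k-1$ blocks. Block $r$ lists all monomials of degree at most $k^2$ in the coordinates of $\iota(S_1),\dots,\iota(S_d)$, each divided by $4k^2$. The other blocks are zero. By polynomial interpolation, the values of $\psi$ at up to $k^2$ distinct positive ports are linearly independent. A sum of $k^2$ values has entries in $[-\frac14,\frac14]$. Therefore:
\begin{equation}\label{eq:pair}
\text{if $\psi$ sums to $0$ modulo $1$ over at most $k^2$ ports, they pair off into opposites.}
\end{equation}

\begin{definition}
A \emph{transcript} of depth $s$ and width $M$ starts with a point $a\in\T^L$ that has all but at most $F$ coordinates in $\lambda I$. Its \emph{views} are $x_0=a$ and
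\[
x_t=\bigl(x_{t-1},\psi(\Lambda_{t,1}),\dots,\psi(\Lambda_{t,M})\bigr)\bmod1\qquad(1\le t\le s),
\]
where each $\Lambda_{t,g}$ is a list for $x_{t-1}$. These lists form \emph{round} $t$ of the transcript. The transcript is \emph{sparse} if in each round the lists have average length at most $2-1/k$. An \emph{execution} consists of $k$ transcripts whose last views sum to zero.
\end{definition}

In an execution, some coordinate of the starting points $a_1,\dots,a_k$ lies in $\lambda I$ for all $k$ of them, because $L>kF$. By rigidity,
\begin{equation}\label{eq:rigid}
\textstyle\sum_jf_ja_j=0\text{ with integers }|f_j|\le k\quad\Longrightarrow\quad f_1=\dots=f_k .
\end{equation}
For the same reason, distinct sets $P$ of equal size have sums $a(P)$ at least $\lambda$ apart.

By~\eqref{eq:pair} and Lemma~\ref{lem:tree}, the $k$ lists with index $(t,g)$ form a tree $T_{t,g}$ on $[k]$. The port with far side $P$ has size $|P|$ and content $x_{t-1}(P)$. These determine $P$, so the tree is unique. Executions of fixed depth and width form a compact semialgebraic set on which the trees are locally constant.

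Let $\Pi$ be a nonempty set of trees on $[k]$. A \emph{module} is a nonempty set that is connected in every tree of $\Pi$. Call $\Pi$ \emph{admissible} if every module other than $[k]$ is a side of an edge in some tree of $\Pi$.

If $\Pi$ is admissible, any two modules are nested or disjoint. Otherwise their intersection is a module properly contained in both. In some tree only one edge leaves the intersection, and both modules must contain its other end, a contradiction. Hence every module with at least two elements is partitioned by its maximal proper submodules, called its \emph{children}. A set $P$ \emph{splits} a module $C$ if $\emptyset\ne P\cap C\ne C$.

Put $Z=k^k$, an upper bound on the number of trees, and $R=2^k(Z+1)2^Z$. Let $\nu=1/(4kZ)$. A \emph{type} is a pair $(J,\rho)$, where $J\subseteq[R]$ has $2^k$ elements and $\rho=\nu^u/2$ for some $u\in[Z+1]$. An execution of depth $R$ \emph{has this type} if there is an admissible $\Pi$ such that in every round of $J$:
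\begin{itemize}
\item each tree of $\Pi$ has relative frequency greater than $\rho$;
\item all other trees together have relative frequency less than $\rho$.
\end{itemize}
This $\Pi$ is unique, and we use its modules. The next lemma says that a single port determines all the modules that its far side splits.

\begin{lemma}\label{lem:know}
Let $\cE,\cE'$ be executions of the same width and type. Let $P_0,P_0'$ be nonempty proper subsets of $[k]$ with $|P_0|=|P_0'|$ and $x_R(P_0)=x'_R(P_0')$. Then we can renumber the transcripts of $\cE'$ so that $P_0=P_0'$, the modules split by $P_0$ and their children are the same in both executions, and $a(C)=a'(C)$ for each of these children $C$.
\end{lemma}

\begin{proof}
Let $\cU_t$ be the set of pairs $(P,P')$ with $|P|=|P'|$ and $x_t(P)=x'_t(P')$. By~\eqref{eq:rigid} it is a partial bijection, so it has at most $2^k$ elements. It is nonempty, closed under complements, and decreasing in $t$. Hence $\cU_t=\cU_{t-1}=:\cU$ for some $t\in J$. The sets occurring first in the pairs of $\cU$ generate a partition of $[k]$ into \emph{atoms}. The sets occurring second define the atoms of $\cE'$.

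Fix $g$, and write $T=T_{t,g}$ and $T'=T'_{t,g}$. Let $(P,P')\in\cU$. The part of $x_t(P)$ with index $(t,g)$ is the sum of $\psi$ over the ports by which edges of $T$ leave $P$. No two of these ports are opposite, and the same holds for $P'$. By~\eqref{eq:pair}, the ports leaving $P$ and $P'$ are equal. So their far sides form pairs in $\cU_{t-1}$. This proves:
\begin{quote}
$(*)$ If an edge of $T$ joins different atoms, then $\cU$ pairs its sides with the sides of an edge of $T'$. The same holds with the executions exchanged.
\end{quote}
In particular, such an edge separates no atom. So each atom is connected in every tree of round $t$, and is a module.

There are at least two atoms, since $(P_0,P_0')\in\cU$. By admissibility and $(*)$, each atom $B$ has a partner $B'$ in $\cU$. Now $\sum_Ba'(B')=\sum_Ba(B)=0$ and $\sum_B|B'|=k$. By~\eqref{eq:rigid}, the sets $B'$ partition $[k]$. Each is a union of atoms of $\cE'$, so $\cE'$ has at least as many atoms as $\cE$. By symmetry the numbers are equal, and the $B'$ are the atoms of $\cE'$. Renumber so that $B'=B$. Then $\cU$ is the identity on unions of atoms. In particular $P_0=P_0'$, and $a=a'$ on such unions.

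By $(*)$, contracting the atoms turns $T$ and $T'$ into the same tree, because two atoms are adjacent exactly when one edge separates them. So a union of atoms is connected in $T$ if and only if it is connected in $T'$. A nonempty set is a module exactly when it is disconnected in less than a $\rho$ fraction of the trees of round $t$. Hence the two executions have the same modules among the unions of atoms.

Finally, modules are nested or disjoint, and a module split by $P_0$ lies in no atom. So it is a union of at least two atoms. Each of these lies in a child, so the children are unions of atoms too.
\end{proof}

\subsection{The Symmetry Test}

A \emph{structure} on $[q]$ gives each element a size in $[k]$, and gives each $p$-tuple of distinct elements a label in $\D$. A module $C$ with children $C_1,\dots,C_q$ defines a structure $\Theta_C$, with sizes $|C_i|$ and labels $h(a(C_{i_1}),\dots,a(C_{i_p}))$.

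Finitely many invariant polynomials separate the orbits of a finite permutation group. So there is a vector $\pi(\Theta,i)$ of rational polynomials, invariant under renumbering, such that $\pi(\Theta,i)=\pi(\Theta,i')$ only if an automorphism of $\Theta$ maps $i$ to $i'$. Append to $\pi$ the sum of the squares of its entries. Pad it with zeros so that its length is the same for all $q\le k$. For $j\in C$, let $C_{i(j)}$ be the child containing $j$, and put
\[
b_j^C=\pi(\Theta_C,i(j))-\frac1{|C|}\sum_{j'\in C}\pi(\Theta_C,i(j')).
\]
Let $b_j$ have one block for each size $2,\dots,k$. The block equals $b_j^C$ if $j$ lies in a module $C$ of that size, and is zero otherwise. These vectors depend only on $\Pi$ and $a_1,\dots,a_k$. Their dimension and norm are bounded in terms of $k$. Only the modules split by $P$ contribute to $b(P)$. In particular $b([k])=0$.

\begin{lemma}\label{lem:sym}
There is $\theta_0>0$, depending only on $k$, such that if $\|b_1\|_\infty\le\theta_0$, then $|h(a(C_1),\dots,a(C_p))|\le1/4$ for some distinct sets $C_1,\dots,C_p$ of equal size.
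\end{lemma}

\begin{proof}
Suppose $b_1^C=0$. The appended entry is a strictly convex function of the others, so all the $\pi(\Theta_C,i)$ are equal and $\Theta_C$ is vertex-transitive. The set of structures is compact. Hence, for small $\theta_0$, every module $C\ni1$ with $|C|\ge2$ has the following property: moving each label of $\Theta_C$ by at most $1/(2k)$ makes it vertex-transitive.

In particular, the children of each such module have equal size. So $k$ is the product of their numbers of children, and one of these numbers is divisible by $p$. The corresponding transitive group has order divisible by $p$, and so contains an element of order $p$. Let $C_1,\dots,C_p$ be a cycle of this element. The labels of this tuple and of its cyclic shift differ by at most $1/k$. Thus $|\omega-1|\,|h|\le1/k$, while $|\omega-1|=2\sin(\pi/p)\ge4/k$.
\end{proof}

\begin{lemma}\label{lem:phi}
For each type and each constant width there is a polynomial-time readout $\Phi$, bounded in terms of $k$, with the following property. Take an execution of this type and width, and a nonempty proper set $P$. If $S$ is negligibly close to $x_R(P)$, then $\Phi(\pm,|P|,S)$ is negligibly close to $b(P)$.
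\end{lemma}

\begin{proof}
On input $(+,r,S)$, approximate an execution $\cE'$ of this type and width, and a set $P'$ of size $r$, with $x'_R(P')$ nearest to $S$. Return $b'(P')$, or zero if there is no such execution.

Under the hypothesis, $x'_R(P')$ is negligibly close to $x_R(P)$. Consider the largest distance between $a(C)$ and $a'(C)$ over the children $C$ of split modules. Minimize it over the renumberings that match $P'$ with $P$ and match these modules and children, and give it the value $1$ if there is none. This is a continuous semialgebraic function of the two executions. By Lemma~\ref{lem:know} it vanishes when $x_R(P)=x'_R(P')$. By the {\L}ojasiewicz inequality it is therefore negligible. So is $b(P)-b'(P')$, because $h$ is $2^{\sqrt N}$-Lipschitz. For negative ports, apply this to the complement of $P$.
\end{proof}

\subsection{The Reduction}

Choose constants in the following order: $\theta$ small in terms of $k$; then $M$ large; then $M^*$ large; then $\theta^*$ small. All layers are built by Lemma~\ref{lem:layer} with the parameters $F_0$ and $\theta^*$.

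\paragraph*{Source} There are $L$ name gadgets. Let $X_0$ be the vector of their wires $z$, multiplied by $\lambda$.

\paragraph*{Layers $1$ to $R+1$} Layer $t$ has input $X_{t-1}$. Its readouts include the entries of $\psi$ and the readout $r-k/2$. Let $X_t$ consist of $X_{t-1}$ and the $\psi$-outputs of all relays of the layer. The \emph{length test} of the layer is the average of the output for $r-k/2$ over its relays.

A \emph{sample} $\mathbf{s}$ of depth $s$ and width $M$ chooses a sequence of $M$ relays, with repetitions allowed, from each of the first $s$ layers. It defines a coordinate projection $\pr_{\mathbf{s}}$ from the space of $X_s$ to the space of views of width $M$. This projection keeps $X_0$. Then, layer by layer, it keeps those outputs of the chosen relays that correspond to monomials in the coordinates already kept. Thus the kept part of $\psi(\sigma,r,S)$ is the value of $\psi$ on the projected port.

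\paragraph*{Symmetry tests} Layer $R+1$ has further readouts $\Phi(\sigma,r,\pr_{\mathbf{s}}S)$, for each type and each sample $\mathbf{s}$ of depth $R$ and width $M$. For each type and each entry of $\Phi$, there is one test: the average of these outputs over all relays and all samples.

\paragraph*{Lock test} Let $\Sigma$ be the set of last views of sparse transcripts of depth $R+1$ and width $M^*$. Layer $R+2$ has input $X_{R+1}$. For each sample $\mathbf{s}^*$ of depth $R+1$ and width $M^*$, it applies the $(\Sigma,2^{-N/2})$-lock to the ports projected by $\pr_{\mathbf{s}^*}$. The last test is the average of these outputs over all relays and all such samples.

\medskip
The number of tests depends only on $k$, as promised. There are $O(1)$ layers, and each has size polynomial in $N$ and the size of the earlier ones. So the network can be built in polynomial time.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
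Apply Lemma~\ref{lem:network}. A solution gives a valid state in which all tests vanish and the total excess is at most $F_0$. Every name gadget and every reader has nonnegative excess. Hence all but at most $F$ coordinates of $X_0$ lie in $\lambda I$, and Lemma~\ref{lem:layer} applies to each layer.

\emph{Step 1: most samples are close to transcripts.} Choose a sample $\mathbf{s}^*$ of depth $R+1$ and width $M^*$ uniformly at random. A \emph{subsample} chooses $M$ of its $M^*$ positions, with repetitions allowed, in each of the first $R$ layers. Call $\mathbf{s}^*$ \emph{typical} if:
\begin{enumerate}
\item[(a)] all its relays are good;
\item[(b)] in each layer, their lists have average length at most $2-1/k$;
\item[(c)] for each symmetry test, the average output over its relays in layer $R+1$ and over its subsamples is at most $\theta$ in absolute value.
\end{enumerate}
We claim that $\mathbf{s}^*$ is typical with probability at least $1-\theta$. Condition (a) fails with probability at most $(R+1)M^*\theta^*$. For the other two, replace the test outputs of bad relays by zero. This makes them bounded, and changes each test by at most $\theta^*$. The sampled averages then have mean $O(\theta^*+1/M^*)$ and variance $O(1/M^*)$, with constants depending on $k$ and $M$. This is because terms that use disjoint positions are independent. Chebyshev's inequality gives (c). It also gives (b), since the readout $r-k/2$ takes the value $k-1-kv/2$ on a list of length $v$, which is zero at $v=2-2/k$.

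For a typical sample, project $X_0$ and the lists of its relays. These data satisfy the equations of a sparse transcript up to $O(2^{-N})$. Adjusting one content in each list, round by round, gives an exact sparse transcript within $O(2^{-N})$. In particular, $\pr_{\mathbf{s}^*}X_{R+1}$ is within $O(2^{-N})$ of $\Sigma$.

\emph{Step 2: some typical sample is close to part of an execution.} The lock outputs of good relays are bounded in terms of $k$, and the lock test vanishes. As $\theta$ and $\theta^*$ are small, some good relay of layer $R+2$ has output less than $1/2$ for some typical sample $\mathbf{s}^*$. The term $d_1(x)$ in Lemma~\ref{lem:lock} is negligible by Step 1. So each projected content of this relay is within $2^{-N/2}$ of $r_e\Sigma$.

This gives $k-1$ further sparse transcripts such that the $k$ last views have a negligible sum. By the {\L}ojasiewicz inequality, there is an execution $\cE^*$ of sparse transcripts whose first transcript is negligibly close to the data of $\mathbf{s}^*$. The next two steps apply to any such $\cE^*$.

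\emph{Step 3: choosing a type.} For each round $t\le R$ of $\cE^*$, there is $u\in[Z+1]$ such that no tree has frequency in $[\nu^{u+1},\nu^u)$. Let $\Pi$ be the set of trees with frequency at least $\nu^u$. The other trees have total frequency less than $\nu^u/(4k)$. By the choice of $R$, the same pair $(u,\Pi)$ occurs in a set $J$ of $2^k$ rounds.

The set $\Pi$ is admissible. Suppose a module $C\ne[k]$ is not a side in any tree of $\Pi$. Then at least two edges leave it in each of these trees, so its degrees sum to at least $2|C|$. Over a round of $J$, the average degree sum of $C$ is then at least $(1-\frac1{4k})2|C|$. This exceeds $(2-\frac1k)|C|$, contradicting sparseness.

Every subsample projects $\cE^*$ to an execution of depth $R$ and width $M$. For large $M$, all but a $\theta$ fraction of these have type $(J,\nu^u/2)$ with the same set $\Pi$. They also have the same starting points, and hence the same vectors $b_j$.

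\emph{Step 4: finding a solution.} Take such a subsample and a relay of $\mathbf{s}^*$ in layer $R+1$. The far sides $P_e$ of the corresponding ports of $\cE^*$ partition $[k]\setminus\{1\}$. By Lemma~\ref{lem:phi}, the output for this type is negligibly close to
\[
\sum_eb(P_e)=-b_1 .
\]
The outputs for the remaining subsamples are bounded in terms of $k$. So (c) gives $\|b_1\|_\infty=O(\theta)$, with a constant depending only on $k$. For small $\theta$, Lemma~\ref{lem:sym} gives a tuple of subset sums, pairwise at least $\lambda$ apart, at which $|h|\le1/4$. By Lemma~\ref{lem:h}, any $2^{-N}$-approximation of this tuple solves the Tucker instance.

To find it, go through the polynomially many samples $\mathbf{s}^*$ whose relays provide lists. For each, approximate an execution of sparse transcripts whose first transcript is nearest to the sampled data, and try all $p$-tuples of its subset sums. By Steps 2 to 4, some attempt succeeds.
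\end{proof}

\section{Future Work}

\paragraph*{Necklaces} Our readers store a whole computation in the position of one cut, so they need exponential precision. Is $\alpha$-ICD still \PPA-$k$-hard for inverse-polynomial error when $k\ge3$? By the equivalence stated in~\cite{GL23}, this would extend the classification to imbalanced necklace splitting.

\paragraph*{More cuts and irrational ratios} The reduction needs the number of extra cuts per copy to be bounded. It says nothing about $(\frac{2(k-1)}{k}+c)n$ cuts for a constant $c>0$. For the same reason, it does not prove hardness for irrational ratios with $2n$ cuts.

\appendix
\section{Proofs of Lemmas~\ref{lem:gate} and~\ref{lem:reader}}\label{sec:pf}

\begin{proof}[Proof of Lemma~\ref{lem:gate}]
By~\eqref{eq:marks} there is at least one mark. Move it by $2^{-N}x$, so that the marks sum to $-1$ modulo $k$. This changes the cost by $O(2^{-N/2})$. Hence $E\ge E':=\sum c(s_e)-(k-1)$, where the $s_e$ are the new marks. Since $c\ge1/8$, there are at most $8(E'+k-1)$ marks. If there are more than $8k$, then $E'\ge1$. Otherwise the terms involving $c_1$ contribute at most $1/4$ in absolute value.

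Represent the marks in $(-\frac14,k-\frac14]$, where $c_0(s)\ge s$. Each of the following cases gives $E'\ge1/4$.
\begin{itemize}
\item If $\sum s_e\ge2k-1$, then $\sum c_0(s_e)\ge2k-1$.
\item If $\sum s_e\le-1$, then at least five marks are negative, and each of these has $c_0\ge k/2$.
\item If $\sum s_e=k-1$ and some $s_e\le1/8$, then $c_0(s_e)-s_e\ge k/4\ge1/2$ for this mark.
\end{itemize}

So suppose $\sum s_e=k-1$ and all $s_e>1/8$. We claim that $\sum c_1(s_e)\ge\frac12\sum\|s_e\|$. This is clear if all the marks are integers. Otherwise $\sum\lfloor s_e\rfloor\le k-2$. Let $s_1$ be the largest mark, and put $w_e=k-1-2\lfloor s_e\rfloor$. For $e\ne1$ we have $w_e+w_1\ge2$ and $w_e\ge w_1$, so $w_e\ge1$. Using $\|s_1\|\le\sum_{e\ne1}\|s_e\|$ twice,
\[
\sum_ec_1(s_e)\ge\sum_{e\ne1}\|s_e\|\bigl(w_e+\min\{w_1,0\}\bigr)\ge\sum_{e\ne1}\|s_e\|\ge\frac12\sum_e\|s_e\|.
\]
Thus $E'\ge\sum\|s_e\|/(32k^2)\ge0$. If $E<\kappa$, then $\sum\|s_e\|<1/8$. The nearest integers $r_e$ are then positive and sum to $k-1$. Moving the displaced mark back gives the required list.
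\end{proof}

For Lemma~\ref{lem:reader} we compose readers. A false guess at one step must cost more than it can gain at all later steps. This forces the weight of a step to be the number of paths that start there, which is exponential in a general circuit. We therefore allow only programs with few paths, and apply the construction twice.

A function $\R\to\R$ has \emph{level $0$} if it is continuous, piecewise linear, constant on its two unbounded pieces, and given explicitly. It has \emph{level $i+1$} if it is computed by a program
\[
u_t=H_t\Bigl(\sum_{t'<t}c_{tt'}u_{t'}\Bigr)\qquad(1\le t\le T),
\]
with input $u_0$, output $u_T$, rational coefficients, and steps $H_t$ of level at most $i$. Write $t'\to t$ if $c_{tt'}\ne0$. The \emph{size} of the function counts its description, the sizes of its steps, and the number of directed paths in this graph. For a fixed level, the values and the Lipschitz constant are at most exponential in a polynomial of the size. A readout has level $i$ if each $\Gamma(+,r,\cdot)$ does. Lemma~\ref{lem:reader} follows from the next two lemmas.

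\begin{lemma}
The readouts $\Gamma_i$ in Lemma~\ref{lem:reader} can be chosen to have level $2$ and polynomial size, and to be bounded by a constant.
\end{lemma}

\begin{proof}
Rescale the grid to $2^{-q}\Z\cap[0,1]$. Let $\vartheta$ be $0$ up to $1/2$, be $1$ from $1/2+2^{-q}/8$ on, and be affine in between. Iterating $u\mapsto2u-\vartheta(u)$ and reading off $\vartheta$ gives the first $q$ binary digits of the input, unless it is within $2^{-q}/8$ of the grid.

Store a string of bits $\beta_1,\beta_2,\dots$ as the number $\sum_j(2\beta_j+1)4^{-j}$. It lies in $[\frac14,\frac12)$ or $[\frac34,1)$ according to the first bit. So reading and deleting the first bit are level-$0$ functions. Each of the following operations is therefore a level-$1$ function of polynomial size, since it consists of one chain and side branches of bounded length:
\begin{itemize}
\item convert the input to the string of its digits;
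\item read two specified bits of a string and prepend their \textsc{nand};
\item convert specified bits of a string to the number they represent.
\end{itemize}
One chain of these operations evaluates the circuit.

Run three such chains on the input shifted by $0$, $1/3$ and $2/3$ of the mesh. At most one shifted input is too close to the grid. So the median of the three results lies between two correct values. Since $\max\{u,v\}=u+\max\{v-u,0\}$, the median takes $O(1)$ further steps. Finally, truncate the result to the range of $g_i$.
\end{proof}

\begin{lemma}
Fix $i$. Any family of level-$i$ readouts bounded by a constant has a reader of accuracy $\tau$. Its size, bound and construction time are polynomial in $N$, $\log(1/\tau)$ and the total size of the readouts.
\end{lemma}

\begin{proof}
At level $0$ a single gate suffices, by Lemma~\ref{lem:gate}. We pass from level $i$ to level $i+1$. Put $\beta=1/(4k^2)$. We first describe the parts, assuming that they work and that their locks are less than $1/2$. The penalty will then enforce this.

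\paragraph*{The first gate} Take a name gadget with wire $z$, and a gate with input $z+2^{-N}x$. Give the gate the $(I+[-\beta,\beta],\beta)$-lock. If $z\in I$, the input lies in the locked set, so the lock is nonnegative. If the lock is less than $1/2$, each content has the form $z_e+y_e$, with $z_e\in r_eI$ and $|y_e|\le k\beta$. By integrality, $\sum z_e=-z$ and $\sum y_e=-2^{-N}x$. The list of our reader is $(\sigma_e,r_e,2^Ny_e)_e$.

A \emph{channel} is a pair of opposite ports with integer contents. Only $O(1)$ channels can occur among the ports $(\sigma_e,r_e,z_e)$. Writing each $z_e$ as a sum of $r_e$ elements of $I$, and adding $z$, gives a zero-sum $k$-tuple. By rigidity no two of these ports are equal, and their sizes prevent them from being opposite. So each channel $\chi$ is used at most once. Its \emph{flag} $\phi_\chi\in\{0,\pm1\}$ is the sign of the port that uses it, or zero.

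The \emph{signature} of the state is $(z,(\phi_\chi)_\chi)$. Encode it by an integer linear form that is injective on sums of at most $k$ signatures. This gives a wire $z'$ with values in a fixed finite set $I'$. Call a signature a \emph{holder} of $\chi$ if its flag for $\chi$ is nonzero. We claim:
\begin{quote}
$(**)$ Among $k$ signatures with sum zero, a channel has either no holder, or exactly one of each sign.
\end{quote}
Indeed, their ports pair off and form a tree by Lemma~\ref{lem:tree}. By rigidity, the channel determines the far side of its positive port, and hence the edge.

\paragraph*{Running a program} Fix a readout $\Gamma$ and a channel $\chi$ whose positive port has size $r$, and write $\phi=\phi_\chi$. Let $v_0$ be the wire that equals $y_e$ if port $e$ uses $\chi$, and zero if no port does. The channel contributes $\phi\,\Gamma(+,r,2^N\phi v_0)$ to the value of $\Gamma$.

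Take a program for $u\mapsto\Gamma(+,r,2^Nu)$. Rescale it so that its steps are bounded by a constant and $|c_{tt'}|\le1$. Let $u_t$ be its values on the input $u_0=\phi v_0$. Let $K\ge1$ be a common Lipschitz constant of the steps. For a small $\tau_0>0$, put $\Delta_t(Y)=\min\{1,|Y|/(K^t\tau_0)\}$. We construct wires $v_t$ that should equal $\phi u_t$. The output for $\Gamma$ is the sum of the wires $v_T$ over all channels.

For step $t$, use an \emph{inner} reader of level $i$ with input $z'+2^{-N}\xi_t$, where $\xi_t=\sum_{t'}c_{tt'}v_{t'}$. Its first readout is the $(I'+[-\beta,\beta],\beta)$-lock. As above, its contents have the form $z'_e+2^{-N}Y_e$, where $z'_e\in r_eI'$, $\sum z'_e=-z'$ and $\sum Y_e=-\xi_t$.

Each $z'_e$ encodes a total flag $\phi_e$ for $\chi$, which lies in $\{0,\pm1\}$ by $(**)$. Call a port \emph{crossing} if $\phi_e\ne0$. Call it \emph{inward} if $\phi_e=0$ and $z'_e$ is a sum of $r_e$ signatures that include a holder of $\chi$. Call it \emph{outward} if its opposite is inward. By $(**)$, no port is both inward and outward. The inner reader has two further readouts:
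\begin{itemize}
\item one with output $v_t$, equal to $-\phi_eH_t(\phi_eY_e)$ on crossing ports and zero on the others;
\item one with output $\pi_t$, equal to $\Delta_t(Y_e)$ on outward ports, $-\Delta_t(Y_e)$ on inward ports, and zero on the others.
\end{itemize}
These are prescribed on $O(1)$ disjoint intervals of contents. They extend to bounded readouts of level $i$, using $O(1)$ copies of $H_t$ and level-$0$ functions.

Ignore the errors of the inner readers for now. Put $o_t=\Delta_{t+1}(v_t-\phi u_t)$, so that $o_0=0$. We claim that
\begin{equation}\label{eq:flow}
o_t\le\pi_t+\sum_{t'\to t}o_{t'} .
\end{equation}
Write each $z'_e$ as a sum of $r_e$ signatures and apply $(**)$. There are three cases.
\begin{enumerate}
\item $\phi\ne0$. One port is crossing, with flag $-\phi$, and the others are outward. Then $v_t=\phi H_t(\phi(\xi_t+Y))$, where $Y$ is the sum of $Y_e$ over the outward ports.
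\item $\phi=0$ and some port is crossing. Exactly two are, with opposite flags, and the others are outward. Then $v_t=H_t(-Y_2)-H_t(Y_1)$ for these two ports, so $|v_t|\le K|\xi_t+Y|$.
\item No port is crossing. Then $\phi=0$, $v_t=0$ and $o_t=0$. If no port is inward, then $\pi_t\ge0$. Otherwise exactly one is inward and the others are outward, so $\pi_t\ge-\Delta_t(\xi_t)$ by subadditivity.
\end{enumerate}
In the first two cases, $|v_t-\phi u_t|\le K\bigl(|Y|+\sum_{t'\to t}|v_{t'}-\phi u_{t'}|\bigr)$. Since $\Delta_t$ is subadditive and decreases with $t$, inequality~\eqref{eq:flow} follows in all three cases.

Let $W_t$ be the number of directed paths that start at $t$, so that $W_t=1+\sum_{t\to t'}W_{t'}$. Multiplying~\eqref{eq:flow} by $W_t$ and summing gives
\begin{equation}\label{eq:paths}
\sum_tW_t\pi_t\ge\sum_to_t\ge o_T .
\end{equation}

\paragraph*{The penalty} Let $E_0\ge0$ be the total excess of the name gadget, the first gate and the inner readers. Let $L_1$ be the lock of the first gate, and $L_2$ the sum of the inner lock outputs. Let $L_3$ be the sum of the left sides of~\eqref{eq:paths} over all readouts and channels. Give the inner readers an exponentially small accuracy, so that their errors affect $L_2$, and the sum of the inequalities~\eqref{eq:paths}, by at most $E_0$ each.

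Choose a polynomial bound $Q_0\ge1$ such that $|L_j|\le Q_0(1+E_0)$, and such that $E_0<1/Q_0$ makes all parts work. The penalty is $\eta L_1+\eta^2L_2+\eta^3L_3$, in addition to those of the inner readers, where $\eta=1/(100Q_0^2)$. The excess $E$ is bounded by the first of the following cases that applies.
\begin{itemize}
\item If $E_0\ge1/Q_0$, the new penalty is at most $E_0/2$ in absolute value, so $E\ge E_0/2\ge1/(2Q_0)$.
\item Otherwise all parts work, $|L_j|\le2Q_0$ and $L_1\ge0$. If $L_1\ge1/2$, then $E\ge E_0+\eta/4$.
\item Otherwise $z'\in I'$, so every inner lock is nonnegative on its list. If one is at least $1/2$, then $E\ge E_0/2+\eta^2/4$.
\item Otherwise~\eqref{eq:paths} applies, and $E\ge E_0/2+\eta^3\sum o_T$.
\end{itemize}
In every case $E\ge E_0/2$, which gives the first property of a reader. If $E<\eta^3$, we are in the last case and every $o_T$ is less than $1$. Taking $K$ and $T$ maximal over the programs, each output then has error at most $K^{T+1}\tau_0E/\eta^3$. Since $1/\eta$ is only polynomial in $\log(1/\tau_0)$, an exponentially small $\tau_0$ makes this at most $\tau E$.
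\end{proof}

\end{document}
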